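\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\bar A}
\newcommand{\V}{\mathcal{V}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The sharp range for partial regularity]{The sharp range for partial regularity of convex integrals with $(p,q)$-growth}
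\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents for which vector-valued minimizers of convex integrals $\int_\Omega F(x,Du)\,dx$ with $|\xi|^p\lesssim F(x,\xi)\lesssim 1+|\xi|^q$ are partially regular. If $\frac1p-\frac1q\le\frac1{n-1}$, then $Du$ is H\"older continuous in an open set of full measure. Ellipticity and H\"older continuity in $x$ are needed only on bounded sets of gradients, and the Lavrentiev phenomenon is allowed. For all other exponents we give a real analytic, autonomous, scalar integrand with a minimizer that is unbounded in every open set. In that range, partial regularity is restored by the a priori assumption $u\in W^{1,s}$ with $s>(n-1)(1-\frac pq)$, and this threshold cannot be lowered. The proof compares $u$ with solutions of a truncated system and removes the set of large gradients by an iteration at a single scale.
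\end{abstract}

\maketitle

\section{Introduction}

This article concerns local minimizers $u:\Omega\subset\R^n\to\R^N$ in the problem
\begin{equation}\label{minF}
\tag{{\(\min F\)}}
\min_u\int_\Omega F(x,Du)\,dx,
\end{equation}
where $F$ is convex in the gradient variable and has $(p,q)$-growth in the sense of Marcellini \cite{Mar89,Mar91}:
\begin{equation}\label{growth}
L^{-1}|\xi|^p\le F(x,\xi)\le L(1+|\xi|^q),\qquad 1<p<q<\infty.
\end{equation}
When $N>1$, minimizers can have singularities even if $F$ is smooth, autonomous and uniformly convex with quadratic growth \cite{SveY02}. The natural goal is therefore \emph{partial regularity}, that is, continuity of $Du$ in an open set of full measure. Under standard growth this is classical \cite{Eva86,GiuM68,Mor68}. Since the work of Acerbi and Fusco \cite{AceF94} on anisotropic energies, it has been a basic question how far apart $p$ and $q$ may be. For general autonomous convex integrands, partial regularity has been proved in the following ranges:
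\begin{enumerate}
\item[(g1)] $p\ge2$ and $q<\min\{p+1,\frac{np}{n-1}\}$, by Passarelli di Napoli and Siepe \cite{PasS96};
\item[(g2)] $\frac qp<1+\frac2n$, by Bildhauer and Fuchs \cite{BilF01};
\item[(g3)] $p\ge2$, $n\ge3$ and $\frac qp<1+\frac2{n-1}$, by Sch\"affner \cite{Sch21}.
\end{enumerate}
The first result assumes the lower bound, and the other two assume both bounds, in
\begin{equation}\label{controlled}
(1+|\xi|^2)^{\frac{p-2}2}|Z|^2\lesssim D^2F(\xi)Z\cdot Z\lesssim(1+|\xi|^2)^{\frac{q-2}2}|Z|^2.
\end{equation}
Gmeineder and Kristensen \cite{GmeK24} reached the bound on $q$ in (g1) for relaxed minimizers of quasiconvex integrals. De Filippis, Koch and Kristensen \cite{DeFKK24} obtained higher differentiability beyond (g3) under a stronger ellipticity condition formulated by duality.

If $F$ is $\alpha$-H\"older continuous in $x$, the usual condition is $\frac qp<1+\frac\alpha n$, see De Maria and Passarelli di Napoli \cite{DeMP11}. For larger gaps one encounters the Lavrentiev phenomenon and scalar minimizers with fractal singular sets \cite{BalDS20,EspLM04,FonMM04}. Recent work on approximation and on partial regularity for energies of double phase type can be found in \cite{HasO26} and \cite{ChaZ26}, respectively.

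To our knowledge, the optimal range for partial regularity has remained unknown, even in the autonomous case. We show that it is
\begin{equation}\label{gap}
\frac1p-\frac1q\le\frac1{n-1}.
\end{equation}
Hirsch and Sch\"affner \cite{HirS21} identified this as the optimal condition for local boundedness of \emph{scalar} minimizers. The next statement combines Theorems~\ref{thm:partial} and~\ref{thm:nowhere} for autonomous integrands.

\begin{corollary}[The autonomous case]\label{cor:autonomous}
Let $n\ge2$, $N\ge1$ and $1<p<q<\infty$.
\begin{enumerate}
\item Assume \eqref{gap}. Let $F\in C^2(\R^{N\times n})$ satisfy \eqref{growth}, with $D^2F(\xi)$ positive definite for every $\xi$. Then for every minimizer $u$ of \eqref{minF} there is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that $u\in C^{1,\alpha}_\loc(\Omega_0)$ for all $\alpha\in(0,1)$.
\item If \eqref{gap} fails, then the energy
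\[
\int_\Omega(1+|Du|^2)^{\frac p2}+(1+|D_nu|^2)^{\frac q2}\,dx
\]
in a cylinder $\Omega$ has a minimizer which is essentially unbounded in every non-empty open subset of $\Omega$.
\end{enumerate}
\end{corollary}

\begin{remark}
Condition \eqref{gap} places no restriction on $q$ when $p\ge n-1$, and otherwise it reads $\frac qp\le1+\frac p{n-1-p}$. For $p\ge2$ it strictly contains each of (g1)--(g3). For example, let $F(\xi)=|\xi|^2+P(\xi)$ with $P$ a non-negative convex polynomial. Partial regularity holds for all such $P$ of a given degree in exactly the following cases:

\smallskip
\centerline{\begin{tabular}{lcccc}
Dimension & $n\le3$ & $n=4$ & $n=5$ & $n\ge6$\\
\hline
Degree of $P$ & arbitrary & $\le6$ & $\le4$ & $\le2$
\end{tabular}}
\end{remark}

\begin{remark}
If $q\ge2$, then the integrand in Corollary~\ref{cor:autonomous}(2) satisfies \eqref{controlled}, so \eqref{gap} is the sharp range in that smaller class as well. If $q<2$, then (g2) contains some exponents outside \eqref{gap}, and we do not determine the sharp range under \eqref{controlled}.
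\end{remark}

Our main results, Theorems~\ref{thm:epsilon} and~\ref{thm:partial}, also cover non-autonomous integrands, with a range of exponents that does not depend on $\alpha$. Moreover, they go beyond \eqref{gap} when more is known about $u$. Set
\[
s_0:=(n-1)\Big(1-\frac pq\Big),
\]
so that \eqref{gap} is equivalent to $p\ge s_0$. We prove that a minimizer is regular wherever it is close to an affine map in the rescaled norm of a space $X$, in each of the following cases:
\begin{enumerate}
\item[(ap1)] $X=W^{1,p}$ and $p\ge s_0$;
\item[(ap2)] $X=W^{1,s}$ and $p<s_0<s<\infty$;
\item[(ap3)] $X=L^\infty$, with $p$ and $q$ arbitrary.
\end{enumerate}
In particular, minimizers in $W^{1,n-1}$ are partially regular for all $p$ and $q$. Theorem~\ref{thm:sharp-s} shows that $s_0$ cannot be replaced by a smaller number in (ap2). The endpoint $s=s_0>p$ is left open. Case (ap3) is a counterpart for convex systems of Savin's theorem \cite{Sav07} on small perturbation solutions of scalar equations.

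The method comes from the work of H\"ast\"o and Ok \cite{HasO23} on scalar quasi-isotropic problems, which builds on that of Baroni, Colombo and Mingione \cite{BarCM18}. They use the fine structure of the integrand only below a certain size of the gradient, and they compare $u$ with the solution of a problem truncated at that size. The error comes from the set of large gradients. It is controlled through a Sobolev--Poincar\'e inequality in which an a priori norm of $u$ pays for the gap between $p$ and $q$.

We truncate outside a small ball around a fixed matrix, which makes the system nearly linear. The reverse H\"older inequality used in \cite{HasO23} is not available to us, and two observations take its place. First, the comparison can be made in $W^{1,m}$ with $m<2$, where the $m$-th power of the error is bounded by the energy $\mu$ carried by the set of large gradients. Second, in a smaller ball the comparison map has small gradient, so it solves the \emph{original} system there. It can thus replace the affine map in the Caccioppoli inequality with no remainder. This leads to a superlinear recursion for $\mu$ on balls shrinking to half the initial radius. As in De Giorgi's iteration, $\mu$ vanishes in the limit. The a priori norm is needed at one scale only, which matters because nothing forces it to decay.

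Section~\ref{sect:prelim} contains the definitions and the linear theory. In Section~\ref{sect:energy} we prove the Sobolev and Caccioppoli inequalities, and in Section~\ref{sect:truncated} we study the truncated system. The main theorems are proved in Section~\ref{sect:partial} and the counterexamples are constructed in Section~\ref{sect:sharp}.

\section{Preliminaries and notation}\label{sect:prelim}

Let $\Omega\subset\R^n$ be a bounded domain, $n\ge2$, $N\ge1$ and $1<p<q<\infty$. The space $\M:=\R^{N\times n}$ carries the Euclidean inner product, and linear maps on $\M$ carry the operator norm. A ball $B_r$ is centered at the origin unless another center is indicated. We write $t':=\frac t{t-1}$ and $(f)_B:=\fint_Bf\,dx$, and we omit the target from the notation for function spaces. The relation $f\lesssim g$ means $f\le cg$ with a constant $c$, and $f\approx g$ means $f\lesssim g\lesssim f$.

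\begin{definition}\label{def:F}
A function $F:\Omega\times\M\to[0,\infty)$ has \emph{convex $(p,q)$-growth} if it is measurable in $x$, convex and $C^1$ in $\xi$, and satisfies \eqref{growth}.

Let $\alpha\in(0,1)$. We call $F$ \emph{$\alpha$-regular at} $(x_0,\xi_0)\in\Omega\times\M$ if, in some neighborhood of this point, $D^2_\xi F$ exists, is continuous and positive definite, and
\[
|D_\xi F(x,\xi)-D_\xi F(y,\xi)|\lesssim|x-y|^\alpha.
\]
\end{definition}

No uniformity with respect to $(x_0,\xi_0)$ is required, and $F$ need not be doubling. A map $u\in W^{1,1}_\loc(\Omega)$ is a \emph{minimizer} of \eqref{minF} if $F(\cdot,Du)\in L^1_\loc(\Omega)$ and
\[
\int_{\supp\phi}F(x,Du)\,dx\le\int_{\supp\phi}F(x,Du+D\phi)\,dx
\]
for all $\phi\in W^{1,1}(\Omega)$ with compact support. By \eqref{growth}, minimizers belong to $W^{1,p}_\loc(\Omega)$.

Given $\alpha\in(0,1)$, we fix
\[
m:=\min\{p,q',\tfrac32\},\quad
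m_1:=\min\{q,2,\tfrac{nm}{n-1}\},\quad
t_0:=\tfrac{2n}{1-\alpha}
\quad\text{and}\quad
\psi(t):=t^{m_1}+t^q.
\]
Note that $1<m<m_1$. Let $\|f\|_{C^{0,\alpha}}$ be the sum of the supremum norm and the H\"older seminorm. In a ball with radius in $[\frac14,1]$ we have $\|f\|_{L^\infty}\lesssim\rho^{-n/m}\|f\|_{L^m}+\rho^\alpha\|f\|_{C^{0,\alpha}}$ for all $\rho>0$, and hence
\begin{equation}\label{interpolation}
\|f\|_{L^\infty}\lesssim\|f\|_{L^m}^{m\vartheta}\,\|f\|_{C^{0,\alpha}}^{1-m\vartheta},
\qquad\vartheta:=\frac\alpha{\alpha m+n}.
\end{equation}

We need the classical $L^t$-theory for systems with constant coefficients, see \cite{DolM95} or \cite[Chapter~7]{GiaM12}. The constant below is independent of the ball by scaling, and of $t$ by interpolation.

\begin{proposition}\label{prop:CZ}
Let $\A$ be a symmetric, positive definite linear map on $\M$. There exists $C_0=C_0(n,N,\A,m,t_0)$ with the following property. For every ball $B$, $t\in[m,t_0]$ and $f\in L^t(B)$, the system $\div(\A Dz)=\div f$ has a unique solution $z\in W^{1,t}_0(B)$, and $\|Dz\|_{L^t(B)}\le C_0\|f\|_{L^t(B)}$.
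\end{proposition}

All systems are understood in the sense of distributions. With $\nu$ the least eigenvalue of $\A$, we set
\begin{equation}\label{omega}
\omega:=\min\Big\{\frac\nu2,\frac1{2C_0}\Big\}.
\end{equation}

\section{Energy estimates with a priori assumptions}\label{sect:energy}

\subsection*{Sobolev inequality}
The next lemma is the only place where the relation between $p$, $q$ and $X$ is used. What matters is that the exponent $p_1$ is strictly larger than $p$. Adapting a radial cut-off function to $w$, so as to use the Sobolev inequality on spheres, is a device of Bella and Sch\"affner \cite{BelS20}, see also \cite{HirS21,Sch21}.

\begin{lemma}\label{lem:cutoff}
Let $X$ be as in \emph{(ap1)}, \emph{(ap2)} or \emph{(ap3)}. There exist $p_1\in(p,q]$ and $c>0$, depending only on $n$, $N$, $p$, $q$ and $X$, with the following property. If $\frac12\le r<R\le1$ and $w\in W^{1,p}(B_R)\cap X(B_R)$, then there is a Lipschitz function $\zeta:B_R\to[0,1]$ with compact support such that $\zeta=1$ in $B_r$, $|D\zeta|\le\frac4{R-r}$ and
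\[
\int_{B_R}|w|^q|D\zeta|^q\,dx\le\frac c{(R-r)^{2q}}
\min\Big\{\|w\|_{X(B_R)}^q,\ \|w\|_{W^{1,p}(B_R)}^{p_1}\|w\|_{X(B_R)}^{q-p_1}\Big\}.
\]
\end{lemma}

\begin{proof}
In Case (ap3) we take a standard cut-off function and $p_1:=\min\{q,\frac{np}{n-1}\}$. The claim follows from the embedding $W^{1,p}\hookrightarrow L^{p_1}$.

In Case (ap1) let $t:=p$ and $\theta:=1$. In Case (ap2) define $t$ by
\[
\frac1t=\frac1q+\frac1{n-1}=\frac pq\cdot\frac1p+\Big(1-\frac pq\Big)\frac1{s_0}.
\]
Then $p<t<s_0<s$, so $\frac1t=\frac\theta p+\frac{1-\theta}s$ for some $\theta\in(0,1)$, and $\theta>\frac pq$ because $s>s_0$. In both cases $p_1:=\theta q\in(p,q]$. By H\"older's inequality, $\|w\|_{W^{1,t}(B_R)}^q$ is bounded by a constant times the minimum in the claim. In both cases also $\frac1t\le\frac1q+\frac1{n-1}$, so that $W^{1,t}(\partial B_\rho)\hookrightarrow L^q(\partial B_\rho)$ uniformly for $\rho\in[\frac12,1]$.

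Let $S$ be the set of $\rho\in(r,\frac{r+R}2)$ for which $w\in W^{1,t}(\partial B_\rho)$, with tangential derivative given by $Dw$, and
\[
\int_{\partial B_\rho}|w|^t+|Dw|^t\,d\mathcal H^{n-1}\le\frac4{R-r}\int_{B_R}|w|^t+|Dw|^t\,dx.
\]
Chebyshev's inequality gives $|S|\ge\frac{R-r}4$. Set $\zeta(x):=|S\cap(|x|,\infty)|/|S|$. Then $|D\zeta(x)|=\chi_S(|x|)/|S|$ almost everywhere, and
\[
\int_{B_R}|w|^q|D\zeta|^q\,dx\le|S|^{1-q}\sup_{\rho\in S}\|w\|_{L^q(\partial B_\rho)}^q
\lesssim(R-r)^{1-q-\frac qt}\|w\|_{W^{1,t}(B_R)}^q.\qedhere
\]
\end{proof}

\subsection*{Normalized integrands}
Rescaling $F$ at a point where it is $\alpha$-regular produces an integrand of the following kind.

\begin{definition}\label{def:normalized}
Let $\A$ and $\omega$ be as in \eqref{omega}, $\Lambda\ge1$ and $\delta,\kappa\in(0,1]$. Let $G:B_1\times\M\to\R$ be measurable in $x$ and convex and $C^1$ in $\xi$, and write $A:=D_\xi G$. We call $G$ \emph{normalized} if, for all $x,y\in B_1$,
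\begin{enumerate}
\item[(G1)] $\Lambda^{-1}|\xi|^p-\Lambda\le G(x,\xi)\le\Lambda(1+|\xi|^q)$ for all $\xi\in\M$;
\item[(G2)] $A(x,\cdot)$ is $C^1$ and $|D_\xi A(x,\xi)-\A|\le\omega$ for $|\xi|\le2\delta$;
\item[(G3)] $|A(x,0)|\le\kappa$, and $|A(x,\xi)-A(y,\xi)|\le\kappa|x-y|^\alpha$ for $|\xi|\le2\delta$.
\end{enumerate}
\end{definition}

Until the end of Section~\ref{sect:partial}, $G$ is normalized and constants depend only on $n$, $N$, $p$, $q$, $X$, $\alpha$, $\A$, $\Lambda$ and $\delta$. In particular, they do not depend on $\kappa$. We write
\[
\V(x,\xi,\tilde\xi):=\big(A(x,\xi)-A(x,\tilde\xi)\big)\cdot(\xi-\tilde\xi)\ge0.
\]

\begin{lemma}\label{lem:pointwise}
Let $x\in B_1$ and $\xi,\tilde\xi\in\M$ with $|\tilde\xi|\le\delta$, and abbreviate $\V:=\V(x,\xi,\tilde\xi)$.
\begin{enumerate}
\item $(A(x,\xi)-A(x,\tilde\xi))\cdot Z\le\frac12\V+c\,\psi(|Z|)$ for every $Z\in\M$.
\item If $|\xi|>2\delta$, then $1+|\xi|^p+|A(x,\xi)|^{q'}\lesssim\V$.
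\item If $|\xi|\le2\delta$, then $|\xi-\tilde\xi|^2\lesssim\V$ and $|A(x,\xi)|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (3) follows from (G2), (G3) and $\omega\le\frac\nu2$. The function
\[
K(Z):=G(x,\tilde\xi+Z)-G(x,\tilde\xi)-A(x,\tilde\xi)\cdot Z
\]
is convex and non-negative, with $K(0)=0$. By (G2), $K(Z)\approx|Z|^2$ for $|Z|\le\delta$. Together with (G1) and $|A(x,\tilde\xi)|\lesssim1$, this gives
\[
K(Z)\lesssim\psi(|Z|)\quad\text{and}\quad|Z|^p\lesssim K(Z)+1\qquad\text{for all }Z\in\M.
\]
Let $Y:=DK(\xi-\tilde\xi)=A(x,\xi)-A(x,\tilde\xi)$. By convexity,
\[
K(2Z)\ge K(\xi-\tilde\xi)+Y\cdot\big(2Z-(\xi-\tilde\xi)\big)\ge2Y\cdot Z-\V,
\]
which proves (1).

The first of these inequalities with $Z=0$ gives $\V\ge K(\xi-\tilde\xi)$. If $|\xi|>2\delta$, then $|\xi-\tilde\xi|>\delta$. Since $K$ increases along rays from the origin, it follows that $\V\gtrsim1$, and then that $|\xi|^p\lesssim\V$. Finally, (1) with $Z:=\tau|Y|^{q'-2}Y$ gives $\tau|Y|^{q'}\le\frac12\V+c+c\tau^q|Y|^{q'}$. Choosing $\tau>0$ small, we obtain $|Y|^{q'}\lesssim\V$, and (2) follows.
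\end{proof}

\subsection*{Caccioppoli inequality}
Without a doubling condition, even a smooth perturbation of a minimizer may have infinite energy, so the Euler--Lagrange system needs justification; compare \cite{CarKP15}. We obtain it together with the Caccioppoli inequality. The use of convexity with the $q$-th power of the cut-off function is familiar from proofs of local boundedness, e.g.\ \cite{CupMM15}.

\begin{lemma}\label{lem:caccioppoli}
Let $v\in W^{1,p}(B_1)$ be a minimizer of the $G$-energy with $G(\cdot,Dv)\in L^1(B_1)$. Let $B\subset B_1$ be a ball, $h\in W^{1,\infty}(B)$ with $|Dh|\le\delta$, and $w:=v-h$. Suppose that $\zeta:B\to[0,1]$ is Lipschitz with compact support and $|w||D\zeta|\in L^q(B)$. Then
\[
\int_B\zeta^q\,\V(x,Dv,Dh)\,dx\le c\int_B\psi(|w||D\zeta|)\,dx-2\int_BA(x,Dh)\cdot D(\zeta^qw)\,dx<\infty.
\]
If $\zeta=1$ in a ball $B'$, then $A(\cdot,Dv)\in L^{q'}(B')$ and $\div A(x,Dv)=0$ in $B'$.
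\end{lemma}

\begin{proof}
Write $\sigma:=A(\cdot,Dv)$. Call $\phi\in W^{1,1}(B)$ admissible if it has compact support and $G(\cdot,Dv+D\phi)\in L^1(B)$. For such $\phi$ and $\tau\in(0,1]$, the quotient $\tau^{-1}(G(x,Dv+\tau D\phi)-G(x,Dv))$ is integrable by convexity and (G1), and its integral is non-negative by minimality. It decreases to $\sigma\cdot D\phi$ as $\tau\searrow0$. By monotone convergence,
\begin{equation}\label{varineq}
\sigma\cdot D\phi\in L^1(B)\quad\text{and}\quad\int_B\sigma\cdot D\phi\,dx\ge0.
\end{equation}

Set $Z:=-q\,w\otimes D\zeta/\zeta$ where $\zeta>0$, and $Z:=0$ elsewhere. Then $D(\zeta^qw)=\zeta^q(Dw-Z)$, so that
\[
Dv-D(\zeta^qw)=(1-\zeta^q)Dv+\zeta^q(Dh+Z).
\]
By convexity and (G1),
\[
-\Lambda\le G\big(x,Dv-D(\zeta^qw)\big)\le(1-\zeta^q)G(x,Dv)+c\big(1+|w|^q|D\zeta|^q\big).
\]
Thus $-\zeta^qw$ is admissible, and \eqref{varineq} gives $\int_B\sigma\cdot D(\zeta^qw)\,dx\le0$. Since $m_1\le q$, we have $\zeta^q\psi(|Z|)\lesssim\psi(|w||D\zeta|)$. Hence Lemma~\ref{lem:pointwise}(1) yields
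\[
(\sigma-A(x,Dh))\cdot D(\zeta^qw)\ge\tfrac12\zeta^q\,\V(x,Dv,Dh)-c\,\psi(|w||D\zeta|).
\]
Integration proves the inequality.

Suppose that $\zeta=1$ in $B'$. Then $\sigma\in L^{q'}(B')$ by Lemma~\ref{lem:pointwise}(2) and (3). Let $\eta\in C^\infty_0(B')$, $\lambda\in\R$ and $\phi:=-\zeta^qw+\lambda\eta$. In $B'$ the map $Dv+D\phi=Dh+\lambda D\eta$ is bounded, and outside $B'$ it is the same as before. So $\phi$ is admissible, and
\[
\lambda\int_{B'}\sigma\cdot D\eta\,dx\ge\int_B\sigma\cdot D(\zeta^qw)\,dx>-\infty.
\]
As $\lambda$ is arbitrary, $\int_{B'}\sigma\cdot D\eta\,dx=0$.
\end{proof}

\section{Truncated problems}\label{sect:truncated}

Let $\Pi$ be the nearest point projection of $\M$ onto $\{|\xi|\le2\delta\}$. We define
\[
\bA(x,\xi):=A(x,\Pi\xi)+\A(\xi-\Pi\xi),
\]
so that $\bA(x,\xi)=A(x,\xi)$ when $|\xi|\le2\delta$. Since $\Pi$ is $1$-Lipschitz, (G2) and (G3) imply that
\begin{gather}
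|\bA(x,\xi)-\bA(x,\tilde\xi)-\A(\xi-\tilde\xi)|\le\omega|\xi-\tilde\xi|,\label{nearlinear}\\
|\bA(x,0)|\le\kappa\quad\text{and}\quad|\bA(x,\xi)-\bA(y,\xi)|\le\kappa|x-y|^\alpha\label{barholder}
\end{gather}
for all $x,y\in B_1$ and all $\xi,\tilde\xi\in\M$. The next lemma plays the part of the harmonic approximation lemma of \cite{HasO23}. By \eqref{nearlinear}, it holds also below the natural exponent $2$.

\begin{lemma}[Harmonic approximation]\label{lem:harmonic}
Let $B\subset B_1$ be a ball and $t\in[m,t_0]$. Suppose that $v\in W^{1,t}(B)$ and $f\in L^t(B)$ satisfy $\div\bA(x,Dv)=\div f$. Then there exists $h\in v+W^{1,t}_0(B)$ with
\[
\div\bA(x,Dh)=0\ \text{ in }B\qquad\text{and}\qquad\|Dv-Dh\|_{L^t(B)}\le2C_0\|f\|_{L^t(B)}.
\]
The same is true for the frozen field $\xi\mapsto\bA(y,\xi)$, for any $y\in B_1$.
\end{lemma}

\begin{proof}
For $w\in W^{1,t}_0(B)$, let $Tw\in W^{1,t}_0(B)$ solve
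\[
\div(\A\,DTw)=\div\big(f+\bA(x,Dv-Dw)-\bA(x,Dv)+\A Dw\big).
\]
By Proposition~\ref{prop:CZ} and \eqref{nearlinear}, $T$ is a contraction with constant $C_0\omega\le\frac12$ for the norm $\|Dw\|_{L^t}$, and $\|DT0\|_{L^t}\le C_0\|f\|_{L^t}$. We take $h:=v-w$, where $w$ is the fixed point. The proof for the frozen field is identical.
\end{proof}

The solutions so obtained are regular, although they need not have finite energy at the outset. The proof combines the perturbation argument of Meyers \cite{Mey63} with Campanato's method.

\begin{lemma}[$C^{1,\alpha}$-regularity]\label{lem:schauder}
Let $\frac14\le r<R\le1$. If $h\in W^{1,m}(B_R)$ satisfies $\div\bA(x,Dh)=0$, then
\[
\|Dh\|_{C^{0,\alpha}(B_r)}\lesssim(R-r)^{-n-1}\big(\|Dh\|_{L^m(B_R)}+\kappa\big).
\]
\end{lemma}

\begin{proof}
\textit{Step 1, linear systems.}
Let $a$ be a measurable field of linear maps on $\M$ with $|a-\A|\le\omega$. Let $z\in W^{1,m}(B_{2\rho}(y))$ satisfy $\div(aDz)=\div g$ with $g$ bounded. We claim that
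\begin{equation}\label{meyers}
\bigg(\fint_{B_\rho(y)}|Dz|^{t_0}\,dx\bigg)^{\frac1{t_0}}\lesssim\bigg(\fint_{B_{2\rho}(y)}|Dz|^m\,dx\bigg)^{\frac1m}+\|g\|_{L^\infty}.
\end{equation}
We may assume that $B_{2\rho}(y)=B_1$ and $(z)_{B_1}=0$. By Proposition~\ref{prop:CZ} and a Neumann series, $\div(aD\,\cdot\,)$ is an isomorphism from $W^{1,t}_0(B_1)$ onto $W^{-1,t}(B_1)$ for every $t\in[m,t_0]$, with bounds independent of $a$. Suppose that $z\in W^{1,t}(B)$ for a concentric ball $B\subset B_1$, and let $\eta\in C^\infty_0(B)$. Then
\[
\div\big(aD(\eta z)\big)=\div\big(a(z\otimes D\eta)+\eta g\big)+(aDz-g)D\eta.
\]
By the Sobolev embedding and its dual, the right-hand side lies in $W^{-1,\tilde t}(B_1)$ for $\tilde t:=\min\{t_0,\frac{nt}{n-1}\}$, with norm at most $c(\eta)(\|z\|_{W^{1,t}(B)}+\|g\|_{L^\infty})$. Uniqueness in $W^{1,t}_0(B_1)$ shows that $\eta z\in W^{1,\tilde t}_0(B_1)$, with the corresponding bound. Starting from $t=m$, we reach \eqref{meyers} in finitely many steps.

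If $Y$ and $Z$ are measurable and $|Y-\A Z|\le\omega|Z|$, then $Y=aZ$ for a field $a$ as above. Indeed, take $a:=\A+(Y-\A Z)\otimes Z/|Z|^2$ where $Z\ne0$, and $a:=\A$ elsewhere. By \eqref{nearlinear}, this applies to $Y:=\bA(x,Dh)-\bA(x,0)$ and $Z:=Dh$. Thus \eqref{meyers} holds for $z=h$ and $g=-\bA(\cdot,0)$. In particular, $h\in W^{1,2}_\loc(B_R)$.

\textit{Step 2, freezing.}
Let $B_\rho(y)\Subset B_R$. We apply Lemma~\ref{lem:harmonic} to the frozen field, with $t=2$ and $f:=\bA(y,Dh)-\bA(x,Dh)$. In view of \eqref{barholder}, we obtain $k\in W^{1,2}(B_\rho(y))$ with
\[
\div\bA(y,Dk)=0\quad\text{and}\quad\fint_{B_\rho(y)}|Dh-Dk|^2\,dx\lesssim\kappa^2\rho^{2\alpha}.
\]
Denote $E(k,\rho):=\fint_{B_\rho(y)}|Dk-(Dk)_{B_\rho(y)}|^2\,dx$. By \eqref{nearlinear}, each difference quotient of $k$ solves a system $\div(aDz)=0$ as in Step~1, and $aZ\cdot Z\ge\frac\nu2|Z|^2$. The linear Caccioppoli inequality and \eqref{meyers} therefore give
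\[
\bigg(\fint_{B_{\rho/4}(y)}|D^2k|^{t_0}\,dx\bigg)^{\frac2{t_0}}\lesssim\rho^{-2}E(k,\rho).
\]
Since $1-\frac n{t_0}=\frac{1+\alpha}2$, Morrey's inequality yields $E(k,\tau\rho)\lesssim\tau^{1+\alpha}E(k,\rho)$ for $\tau\in(0,1)$. Consequently,
\[
E(h,\tau\rho)\lesssim\tau^{1+\alpha}E(h,\rho)+\tau^{-n}\kappa^2\rho^{2\alpha}.
\]
Let $\rho_0:=\frac{R-r}4$ and $y\in B_{r+\rho_0}$. As $1+\alpha>2\alpha$, iteration with a small fixed $\tau$ gives $E(h,\rho)\lesssim\rho^{2\alpha}(\rho_0^{-2\alpha}E(h,\rho_0)+\kappa^2)$ for $\rho\le\rho_0$. By Step~1,
\[
\bigg(\fint_{B_{\rho_0}(y)}|Dh|^2\,dx\bigg)^{\frac12}\lesssim\rho_0^{-\frac nm}\|Dh\|_{L^m(B_R)}+\kappa.
\]
The claim follows from Campanato's characterization of H\"older continuity \cite[Chapter~5]{GiaM12}, since $\alpha+\frac nm\le n+1$.
\end{proof}

\section{Partial regularity}\label{sect:partial}

We can now prove the first main theorem. Away from the single point $(x_0,\xi_0)$, it assumes nothing about $F$ except convex $(p,q)$-growth.

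\begin{theorem}\label{thm:epsilon}
Let $F$ have convex $(p,q)$-growth and be $\alpha$-regular at $(x_0,\xi_0)$. Let $X$ be as in \emph{(ap1)}, \emph{(ap2)} or \emph{(ap3)}. Then there exist $\epsilon,R_0>0$ with the following property. Suppose that $u$ is a minimizer of \eqref{minF} and that, for some $R\in(0,R_0]$ and $b\in\R^N$, the map
\[
v(x):=\frac{u(x_0+Rx)-b}R-\xi_0x
\]
satisfies $\|v\|_{X(B_1)}\le\epsilon$. Then $u\in C^{1,\alpha}(B_{R/4}(x_0))$.
\end{theorem}

\begin{proof}
The number $\epsilon\in(0,1)$ will be decreased finitely many times.

\textit{Step 1, normalization and initial estimate.}
Let $\A:=D^2_\xi F(x_0,\xi_0)$ and let $\omega$ be given by \eqref{omega}. Choose $\delta\in(0,1]$ and a ball $B_{R_1}(x_0)\Subset\Omega$ such that $|D^2_\xi F-\A|\le\omega$ and the H\"older condition of Definition~\ref{def:F} hold in $B_{R_1}(x_0)\times\{|\xi-\xi_0|\le2\delta\}$. For $R\le R_1$ set
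\[
G(x,\xi):=F(x_0+Rx,\xi_0+\xi)-D_\xi F(x_0,\xi_0)\cdot\xi.
\]
By \eqref{growth} and Young's inequality, (G1) holds with $\Lambda$ independent of $R$. Condition (G2) is clear, and (G3) holds with $\kappa$ a fixed multiple of $R^\alpha$. We choose $R_0\le R_1$ so that $\kappa\le\epsilon$. The linear term is a null Lagrangian, so $v$ is a minimizer of the $G$-energy in $B_1$, and its energy is finite.

Take $\zeta$ from Lemma~\ref{lem:cutoff} for $w=v$ and the radii $\frac34$ and $1$, so that $\big\||v||D\zeta|\big\|_{L^q(B_1)}\lesssim\epsilon$. Lemma~\ref{lem:caccioppoli} with $h=0$ shows that $I:=\int_{B_1}\zeta^q\,\V(x,Dv,0)\,dx$ is finite and that
\[
I\lesssim\epsilon+\kappa\int_{B_1}\zeta^q|Dv|+|v||D\zeta|\,dx\lesssim\epsilon+\epsilon I.
\]
Here we used $|Dv|\lesssim1+\V(x,Dv,0)$, from Lemma~\ref{lem:pointwise}(2). Thus $I\lesssim\epsilon$ for small $\epsilon$. Lemma~\ref{lem:caccioppoli} also shows that $\sigma:=A(\cdot,Dv)$ satisfies $\div\sigma=0$ in $B_{3/4}$.

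For $j\ge0$ let $r_j:=\frac12+2^{-j-2}$, $B^j:=B_{r_j}$ and $\tilde B^j:=B_{(r_j+r_{j+1})/2}$, so that $B^{j+1}\subset\tilde B^j\subset B^j\subset B_{3/4}$. We measure the set of large gradients by the decreasing sequence
\[
\mu_j:=\int_{B^j\cap\{|Dv|>2\delta\}}1+|Dv|^p+|\sigma|^{q'}\,dx.
\]
From $I\lesssim\epsilon$, Lemma~\ref{lem:pointwise}(2) and (3), and $m\le\min\{p,2\}$ we obtain
\begin{equation}\label{initial}
\mu_0\le c_0\epsilon\qquad\text{and}\qquad\|v\|_{W^{1,m}(B^0)}\lesssim\epsilon^{\frac12}.
\end{equation}
We assume that $c_0\epsilon\le1$ and set $\gamma:=2q+n+1$.

\textit{Step 2, harmonic approximation.}
Let $f:=\bA(\cdot,Dv)-\sigma$. Then $\div\bA(x,Dv)=\div f$ in $B^0$, and $f=0$ where $|Dv|\le2\delta$. Elsewhere $|f|\lesssim1+|Dv|+|\sigma|$. Since $m\le\min\{p,q'\}$, it follows that $\int_{B^j}|f|^m\,dx\lesssim\mu_j$. By Lemma~\ref{lem:harmonic} and the Poincar\'e inequality, there is a solution $h_j$ of $\div\bA(x,Dh_j)=0$ in $B^j$ such that $w_j:=v-h_j$ satisfies
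\begin{equation}\label{comparison}
\|w_j\|_{W^{1,m}(B^j)}^m\lesssim\mu_j.
\end{equation}
By \eqref{initial} and \eqref{comparison}, $\|h_j\|_{W^{1,m}(B^j)}\lesssim\epsilon^{1/2}$. Hence Lemma~\ref{lem:schauder} gives
\begin{equation}\label{hjholder}
\|Dh_j\|_{C^{0,\alpha}(\tilde B^j)}\lesssim2^{\gamma j}\epsilon^{\frac12}.
\end{equation}
Furthermore, $Dh_{i+1}-Dh_i=Dw_i-Dw_{i+1}$ in $B^{i+1}$. From \eqref{interpolation}, \eqref{comparison} and \eqref{hjholder} we conclude that $\|Dh_{i+1}-Dh_i\|_{L^\infty(\tilde B^{i+1})}\lesssim2^{\gamma i}\mu_i^\vartheta$. We sum these estimates and use \eqref{hjholder} for $h_0$:
\begin{equation}\label{hjbound}
\|Dh_j\|_{L^\infty(\tilde B^j)}\le c_1\epsilon^{\frac12}+c_1\sum_{i=0}^{j-1}2^{\gamma i}\mu_i^\vartheta.
\end{equation}

\textit{Step 3, superlinear decay.}
Let $p_1$ be from Lemma~\ref{lem:cutoff} and $\beta:=\min\{\frac{m_1}m,\frac{p_1}p\}-1>0$. We claim that
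\begin{equation}\label{recursion}
\|Dh_j\|_{L^\infty(\tilde B^j)}\le\delta\quad\Longrightarrow\quad\mu_{j+1}\le c_22^{\gamma j}\mu_j^{1+\beta}.
\end{equation}
Assume the bound on the left. At points of $\tilde B^j$ where $|Dv|\le2\delta$ we have $|Dw_j|\le3$, so $|Dw_j|^p\lesssim|Dw_j|^m$. At the other points, $|Dw_j|\le2|Dv|$. Therefore $\int_{\tilde B^j}|Dw_j|^p\,dx\lesssim\mu_j$. By the Poincar\'e inequality, \eqref{comparison} and $\mu_j\le1$,
\[
\|w_j\|_{W^{1,p}(\tilde B^j)}\lesssim\|Dw_j\|_{L^p(\tilde B^j)}+\|w_j\|_{L^m(\tilde B^j)}\lesssim\mu_j^{1/p}.
\]
In addition, $\|h_j\|_{W^{1,\infty}(\tilde B^j)}\lesssim1$, so the a priori bound on $v$ gives $\|w_j\|_{X(\tilde B^j)}\lesssim1$.

Take $\zeta$ from Lemma~\ref{lem:cutoff} for $w_j$ and the balls $B^{j+1}\subset\tilde B^j$. In $\tilde B^j$ the field $A(x,Dh_j)=\bA(x,Dh_j)$ is bounded and divergence free. Hence the last integral in Lemma~\ref{lem:caccioppoli} vanishes for $h=h_j$. Using Lemmas~\ref{lem:pointwise}(2), \ref{lem:caccioppoli} and~\ref{lem:cutoff} in turn, we find that
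\[
\mu_{j+1}\lesssim\int_{B^{j+1}}\V(x,Dv,Dh_j)\,dx\lesssim\int_{\tilde B^j}\psi(|w_j||D\zeta|)\,dx
\lesssim2^{\gamma j}\Big(\|w_j\|_{L^{m_1}(B^j)}^{m_1}+\mu_j^{p_1/p}\Big).
\]
The embedding $W^{1,m}\hookrightarrow L^{m_1}$ and \eqref{comparison} bound the first term in the parentheses by $c\mu_j^{m_1/m}$. This proves \eqref{recursion}.

\textit{Step 4, conclusion.}
Fix $\Theta>1$ with $\Theta^\beta\ge2^\gamma$ and $\Theta^\vartheta\ge2^{\gamma+1}$. Then choose $\epsilon$ so small that also
\[
c_1\epsilon^{\frac12}+2c_1(c_0\epsilon)^\vartheta\le\delta\qquad\text{and}\qquad c_2(c_0\epsilon)^\beta\le\Theta^{-1}.
\]
We show by induction that $\mu_j\le c_0\epsilon\,\Theta^{-j}$. For $j=0$ this is \eqref{initial}. If it holds up to the index $j$, then \eqref{hjbound} gives $\|Dh_j\|_{L^\infty(\tilde B^j)}\le\delta$. By \eqref{recursion},
\[
\mu_{j+1}\le c_2(c_0\epsilon)^\beta\,(2^\gamma\Theta^{-\beta})^j\,c_0\epsilon\,\Theta^{-j}\le c_0\epsilon\,\Theta^{-j-1}.
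\]

Thus $\mu_j\to0$, which means that $|Dv|\le2\delta$ almost everywhere in $B_{1/2}$. So $v$ itself solves $\div\bA(x,Dv)=0$ in $B_{1/2}$, and $v\in C^{1,\alpha}(B_{1/4})$ by Lemma~\ref{lem:schauder}.
\end{proof}

In Cases (ap1) and (ap2) the smallness assumption holds at every Lebesgue point of the gradient. This gives the second main theorem.

\begin{theorem}\label{thm:partial}
Let $F$ have convex $(p,q)$-growth and let $u$ be a minimizer of \eqref{minF}. Assume that
\begin{enumerate}
\item $\frac1p-\frac1q\le\frac1{n-1}$ and $s=p$; or
\item $\frac1p-\frac1q>\frac1{n-1}$ and $u\in W^{1,s}_\loc(\Omega)$ for some finite $s>(n-1)(1-\frac pq)$.
\end{enumerate}
Let $\Omega_0$ be the set of points $x_0\in\Omega$ for which there exists $\xi_0\in\M$ such that $F$ is $\alpha$-regular at $(x_0,\xi_0)$ and
\[
\liminf_{R\to0}\fint_{B_R(x_0)}|Du-\xi_0|^s\,dx=0.
\]
Then $\Omega_0$ is open and $u\in C^{1,\alpha}_\loc(\Omega_0)$. The set $\Omega_0$ contains almost every $x$ such that $F$ is $\alpha$-regular at $(x,Du(x))$. In particular, $|\Omega\setminus\Omega_0|=0$ if $F$ is $\alpha$-regular at every point.
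\end{theorem}

\begin{proof}
The space $X:=W^{1,s}$ is as in (ap1) or (ap2). Let $x_0\in\Omega_0$, and define $v$ as in Theorem~\ref{thm:epsilon} with $b:=(u)_{B_R(x_0)}$. Then $(v)_{B_1}=0$, so
\[
\|v\|_{W^{1,s}(B_1)}^s\lesssim\fint_{B_R(x_0)}|Du-\xi_0|^s\,dx
\]
by the Poincar\'e inequality. Hence Theorem~\ref{thm:epsilon} applies for some $R$, and $u$ is $C^{1,\alpha}$ near $x_0$ with $Du(x_0)=\xi_0$. The points at which $F$ is $\alpha$-regular form an open set, so a neighborhood of $x_0$ lies in $\Omega_0$. The remaining claims follow from the Lebesgue differentiation theorem.
\end{proof}

An integrand as in Corollary~\ref{cor:autonomous}(1) is $\alpha$-regular at every point for every $\alpha\in(0,1)$, and then $\Omega_0$ does not depend on $\alpha$. That part of the corollary follows.

\section{Sharpness of the assumptions}\label{sect:sharp}

In this section we assume that \eqref{gap} fails. With $d:=n-1$, this means that
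\[
p<\frac{pq}{q-p}<d\qquad\text{and}\qquad p<s_0<d.
\]
We write $x=(x',x_n)$ and $\xi=(\xi',\xi_n)$ in $\R^d\times\R$, and denote balls and gradients in $\R^d$ by $B'$ and $D'$. Let $\Omega:=B'_1\times(1,2)$, and let $(z_j)_{j\ge1}$ be a dense sequence in $B'_1$. Both examples are scalar.

The examples of Giaquinta \cite{Gia87} and Marcellini \cite{Mar91} are unbounded along one line. We use the same kind of singularity, but only as a subsolution. Its part above a high level has arbitrarily small energy, so countably many copies can be placed below a single minimizer.

\begin{theorem}\label{thm:nowhere}
Let $\frac1p-\frac1q>\frac1{n-1}$ and $F(\xi):=(1+|\xi|^2)^{p/2}+(1+\xi_n^2)^{q/2}$. Then \eqref{minF} has a minimizer $u:\Omega\to\R$ of finite energy which is essentially unbounded in every non-empty open subset of $\Omega$.
\end{theorem}

\begin{proof}
\textit{Step 1, a singular subsolution.}
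For a large constant $M$, consider
\[
U(x):=Me^{x_n}|x'|^{-\frac p{q-p}},\qquad0<|x'|\le2,\quad1\le x_n\le2.
\]
Then $D_nU=D_{nn}U=U\ge1$, $|DU|\approx U/|x'|$ and $|D^2U|\lesssim U/|x'|^2$, with constants independent of $M$. The first term of $F$ contributes to $\div DF(DU)$ at most $c|DU|^{p-2}|D^2U|\lesssim U^{p-1}|x'|^{-p}$ in absolute value. With $g(t):=(1+t^2)^{q/2}$, the second term contributes
\[
g''(U)\,U\gtrsim U^{q-1}\ge M^{q-p}U^{p-1}|x'|^{-p}.
\]
We fix $M$ so large that $\div DF(DU)\ge0$ for $x'\ne0$, and set $U_j(x):=U(x'-z_j,x_n)$.

Let $Y$ be the Banach space of those $w\in W^{1,p}(\Omega)$ with $D_nw\in L^q(\Omega)$. It consists exactly of the functions with finite energy. Both $|DU|^p$ and $U^q$ are comparable to $|x'|^{-pq/(q-p)}$, and $\frac{pq}{q-p}<d$. Hence $U_j\in Y$. We claim that
\begin{equation}\label{subsolution}
\int_\Omega DF(DU_j)\cdot D\phi\,dx\le0\qquad\text{for all non-negative }\phi\in Y\cap W^{1,p}_0(\Omega).
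\end{equation}
The integral converges by H\"older's inequality, so by truncation we may assume that $\phi$ is bounded. Let $\chi_\rho=\chi_\rho(x')$ be a smooth function with values in $[0,1]$ that vanishes in $B'_\rho(z_j)$, equals $1$ outside $B'_{2\rho}(z_j)$ and satisfies $|D\chi_\rho|\le2/\rho$. Away from the line $\{x'=z_j\}$, the field $DF(DU_j)$ is smooth up to $\partial\Omega$. So \eqref{subsolution} holds for $\chi_\rho\phi$, by integration by parts. The term containing $D\chi_\rho$ involves only the first $d$ components of $DF$, and is bounded by
\[
c\,\|\phi\|_{L^\infty}\|DU_j\|_{L^p}^{p-1}\|D\chi_\rho\|_{L^p}\lesssim\rho^{\frac dp-1}.
\]
Since $p<d$, the claim follows as $\rho\to0$.

\textit{Step 2, comparison.}
Choose constants $k_j$ so large that $\|(U_j-k_j)_+\|_Y\le2^{-j}$, and set $u_0:=\sum_j(U_j-k_j)_+\in Y$. By the direct method and strict convexity, the energy has a unique minimizer $u$ in $u_0+W^{1,p}_0(\Omega)$, and $u\in Y$. It is also a minimizer in the sense of Section~\ref{sect:prelim}, since competitors of finite energy lie in $W^{1,p}$.

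Fix $j$ and let $\phi:=(U_j-k_j-u)_+\in Y$. As $0\le\phi\le(u_0-u)_+$, we have $\phi\in W^{1,p}_0(\Omega)$. In the set $\{\phi>0\}$ we have $Du=DU_j-D\phi$. By convexity and \eqref{subsolution},
\[
\int_{\{\phi>0\}}F(Du)\,dx\ge\int_{\{\phi>0\}}F(DU_j)\,dx=\int_{\{\phi>0\}}F(Du+D\phi)\,dx.
\]
Thus the energy of $u+\phi$ does not exceed that of $u$, and $\phi=0$ by uniqueness. So $u\ge U_j-k_j$ almost everywhere, for every $j$. Each non-empty open subset of $\Omega$ meets one of the lines $\{x'=z_j\}$, and the theorem follows.
\end{proof}

For $N>1$, the map $(u,0,\dots,0)$ is a minimizer of the energy in Corollary~\ref{cor:autonomous}(2), because discarding the other components of a competitor does not increase that energy. This completes the proof of Corollary~\ref{cor:autonomous}.

Finally, we show that Theorem~\ref{thm:partial}(2) is false for every $s<s_0$. We use the following estimate of Iwaniec \cite{Iwa83}, in the local form of \cite{KinZ99}: if $w\in W^{1,p}(B'_2)$ solves $\Delta_pw=\div W$ with $W\in L^{s/(p-1)}(B'_2)$ and $p\le s<\infty$, then $w\in W^{1,s}_\loc(B'_2)$. Here $\Delta_pw:=\div(|D'w|^{p-2}D'w)$.

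\begin{theorem}\label{thm:sharp-s}
Let $\frac1p-\frac1q>\frac1{n-1}$. There exist $F:\Omega\times\R^n\to[0,\infty)$ with convex $(p,q)$-growth and a minimizer $u$ of \eqref{minF} with the following properties.
\begin{enumerate}
\item $F$ is smooth and $D^2_\xi F$ is positive definite where $\xi'\ne0$, and everywhere if $p=2$.
\item $u\in W^{1,s}(\Omega)$ for every $s\in[p,s_0)$, and $D'u\ne0$ in a set of positive measure.
\item $u$ is essentially unbounded in every non-empty open subset of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1, the function.}
Choose a radial, non-negative $f_0\in C^\infty_0(B'_{1/2})$ such that the solution $w_0\in W^{1,p}_0(B'_1)$ of $-\Delta_pw_0=f_0$ satisfies $w_0\ge1$ in $B'_{1/2}$. For $j\ge1$ set
\[
\rho_j:=2^{-j^2},\qquad M_j:=2^j\rho_j^{-\frac p{q-p}}\qquad\text{and}\qquad
f_j(x'):=M_j^{p-1}\rho_j^{-p}f_0\Big(\frac{x'-z_j}{\rho_j}\Big).
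\]
The gradient $W_j$ of the Newtonian potential of $f_j$ satisfies $-\div W_j=f_j$ and
\[
|W_j(x')|\lesssim\Big(\frac{M_j}{\rho_j}\Big)^{p-1}\Big(1+\frac{|x'-z_j|}{\rho_j}\Big)^{1-d}.
\]
Let $s\in[p,s_0)$. Then $\frac{(d-1)s}{p-1}>d$ because $p<d$. Since $M_j/\rho_j=2^j\rho_j^{-d/s_0}$, we get
\[
\int_{\R^d}|W_j|^{\frac s{p-1}}\,dx'\lesssim2^{js}\rho_j^{d(1-s/s_0)}.
\]
Hence $W:=\sum_jW_j$ converges absolutely in $L^{s/(p-1)}(\R^d)$ for every such $s$.

Let $w\in W^{1,p}_0(B'_2)$ solve $-\Delta_pw=-\div W=\sum_jf_j$. Then $w\in W^{1,s}(B'_1)$ for all $s\in[p,s_0)$. The comparison principle gives $w\ge0$, and then $w\ge M_jw_0((\cdot-z_j)/\rho_j)$ in $B'_{\rho_j}(z_j)$. Therefore
\begin{equation}\label{wlarge}
w\ge M_j\quad\text{almost everywhere in }B'_{\rho_j/2}(z_j)\supset\supp f_j.
\end{equation}
So $w$ is essentially unbounded in every non-empty open subset of $B'_1$, and in particular it is not constant. Thus $u(x):=x_nw(x')$ has properties (2) and (3).

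\textit{Step 2, the integrand.}
Let $\Gamma\in C^\infty(\R)$ be convex, with $\Gamma=0$ in $(-\infty,\frac12]$ and $\Gamma'=1$ in $[1,\infty)$. Then $0\le\Gamma(t)\le t_+$ and $\Gamma(t)\lesssim|t|^q$. Define
\[
F(x,\xi):=\frac1p|\xi'|^p+(1+\xi_n^2)^{\frac p2}+\frac{x_n^p}p\sum_{j\ge1}f_j(x')\,M_j\,\Gamma\Big(\frac{\xi_n}{M_j}\Big).
\]
Only finitely many terms of the sum are non-zero when $\xi$ lies in a bounded set, so (1) holds. Since $\|f_j\|_{L^\infty}M_j^{1-q}\lesssim2^{-j(q-p)}$, the sum is at most $c|\xi_n|^q$. Hence $F$ has convex $(p,q)$-growth. The energy of $u$ is finite, because $D_nu=w$ and $\sum_j\int f_jw\,dx'=\int W\cdot D'w\,dx'<\infty$.

It suffices to verify minimality for $\phi\in W^{1,p}(\Omega)$ with compact support. We use convexity to estimate the change in each part of the energy when $u$ is replaced by $u+\phi$. The change in the first part is at least
\[
\int_\Omega x_n^{p-1}|D'w|^{p-2}D'w\cdot D'\phi\,dx=\sum_j\int_\Omega x_n^{p-1}f_j\phi\,dx=-\sum_j\int_\Omega\frac{x_n^p}pf_jD_n\phi\,dx.
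\]
The series converges absolutely, since $\sum_j\|W_j\|_{L^{p'}}<\infty$. The change in the second part is at least $\int_\Omega p(1+w^2)^{\frac p2-1}w\,D_n\phi\,dx$, which is zero because $w$ does not depend on $x_n$. By \eqref{wlarge}, $\Gamma'(w/M_j)=1$ in $\supp f_j$, so the change in the $j$-th term of the third part is at least $\int_\Omega\frac{x_n^p}pf_jD_n\phi\,dx$. These lower bounds add up to zero, and so $u$ is a minimizer.
\end{proof}

\end{document}
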